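# Sharp thresholds for unit fractions summing to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** Croot proved that a set of smooth integers with a normal number of prime factors, lying in a short range and having reciprocal sum greater than 6, contains a subset with reciprocal sum 1. We remove the smoothness and range conditions and replace 6 by $2+\varepsilon$. The constant 2 is optimal. We deduce that the least $N$ for which every $r$-colouring of $\{2,\dots,N\}$ contains a monochromatic set with reciprocal sum 1 is $e^{(2+o(1))r}$. We also prove that the largest reciprocal sum of a subset of $\{1,\dots,N\}$ with no subsum equal to 1 is asymptotic to $\frac12e^{\gamma}(\log\log N)^2$. The best previous upper bound was $(\log N)^{4/5+o(1)}$.

## 1. Introduction

For a finite set $A$ of positive integers, let $R(A)=\sum_{n\in A}1/n$ be its *mass*, and let $Q(A)$ be its least common multiple. Call $A$ *unit-free* if no subset of $A$ has mass 1. Define:

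- $F(r)$, the least $N$ such that $\{2,\dots,N\}$ cannot be partitioned into $r$ unit-free sets;
- $\lambda(N)$, the largest mass of a unit-free subset of $\{1,\dots,N\}$.

### Previous results

Let $\mathcal C'(N,N^{1+\delta};\theta)$ be the set of integers $n\in[N,N^{1+\delta}]$ whose prime power divisors are all at most $N^\theta$ and which satisfy $\omega(n)\sim\Omega(n)\sim\log\log n$. As in [3], the last condition is understood so that almost all integers satisfy it.

The Main Theorem of Croot [3] says that if $\delta,\theta>0$, $\delta+\theta<1/4$ and $N$ is large, then every unit-free subset of this set has mass at most 6. Croot used it to settle a conjecture of Erdős and Graham [4], obtaining
$$e^{(1-o(1))r}\le F(r)\le e^{167000r}$$
for large $r$.

For arbitrary sets, Bloom [1] proved
$$\lambda(N)\ll \frac{\log N\,\log\log\log N}{\log\log N}$$
and suggested that $\lambda(N)\le(\log N)^{o(1)}$. Liu and Sawhney [6] proved $\lambda(N)\le(\log N)^{4/5+o(1)}$ and left the bound $(\log N)^{o(1)}$ as an open problem. A construction of Pomerance (see [1]) gives $\lambda(N)\gg(\log\log N)^2$, and Erdős speculated that this might be the true order (see [2]). To my knowledge, these are the best bounds previously known.

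### New results

**Theorem 1.** *Fix $\alpha,\varepsilon>0$ and let $N$ be sufficiently large. Let $A\subseteq[1,N]$ satisfy $\omega(n)\ge\alpha\log\log N$ for all $n\in A$. If*
$$R(A)\ge\lfloor e/\alpha\rfloor+\varepsilon,$$
*then $A$ has a subset of mass 1. In particular, mass $2+\varepsilon$ suffices whenever $\alpha>e/3=0.906\ldots$.*

*The constant 2 is optimal even under Croot's hypotheses: for all fixed $\delta,\theta>0$, the set $\mathcal C'(N,N^{1+\delta};\theta)$ has a unit-free subset of mass $2-o(1)$.*

Applying this with $N^{1+\delta}$ in place of $N$ gives Croot's Main Theorem with $2+\varepsilon$ in place of 6, for every $\delta$, and with no smoothness condition.

**Theorem 2.** *As $r\to\infty$, we have $F(r)=e^{(2+o(1))r}$.*

This improves both of Croot's bounds.

**Theorem 3.** *With $\gamma$ denoting Euler's constant,*
$$\lambda(N)=\frac{e^\gamma}{2}(\log\log N)^2+O\big(\log\log N\,(\log\log\log N)^2\big).$$

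### Method and credit

We factor most integers as $n=uv$ and regard them as edges of bipartite graphs. After deleting a few edges, these graphs split into well-connected *pieces*. In Section 3 we show that the subsums of a piece $B$ include every multiple of $1/Q(B)$ that is not close to the ends of $[0,R(B)]$. In Section 4 we glue pieces whose least common multiples have a large common divisor. It follows that, apart from an explicit exceptional set and a set of small mass, a unit-free set splits into almost coprime parts, each of mass at most about 1. The upper bounds then follow by counting primes.

The Fourier framework is due to Croot [3] and was developed by Bloom [1] and by Liu and Sawhney [6]. The device of proving that two nearby integers are equal by finding many common prime factors also comes from these papers. Sampling with a matched mean, in order to reach all admissible fractions, follows [6].

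Li [5], building on work of Tang described there, analysed a complete bipartite graph between two widely separated ranges of primes. Three ingredients below have counterparts in [5]: the divisor count in Case 3 of Lemma 7, the agreement of small residues at a vertex in Lemma 8, and the observation in Lemma 9 that at most one residue at a vertex has low energy. Lemmas 5 and 6 are standard graph arguments. The lower bound in Theorem 3 refines Pomerance's construction.

The main new steps are the treatment of arbitrary well-connected graphs, the two-prime argument in Case 4 of Lemma 7, the sampling in Lemma 9, the gluing, and the colouring construction.

### Notation and standard facts

We write $L=\log\log N$ and $\mathrm e(x)=e^{2\pi ix}$, and $\|x\|$ is the distance from $x$ to $\mathbb Z$. The letters $p,q,\ell$ denote primes. The notation $p\,\|\,n$ means that $p\mid n$ and $p^2\nmid n$. An integer is *$y$-smooth* if all its prime factors are at most $y$. In a fraction $t\bar b/a$, the symbol $\bar b$ denotes an inverse of $b$ modulo $a$.

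We use the prime number theorem and Mertens' estimates freely (see [7]). In particular,
$$\prod_{p\le x}\Big(1-\frac1p\Big)^{-1}=e^\gamma\log x+O(1),\qquad \sum_{p\le x}\frac{\log\log p}{p}=\frac12(\log\log x)^2+O(1).\tag{1}$$

Call $n\le N$ *typical* if $|\omega(n)-L|\le L/20$. By the Hardy–Ramanujan theorem, the integers up to $N$ that are not typical have mass $o(\log N)$.

## 2. Classifying the integers

Given an integer $n$, let $X$ be the power of 2 with $X/2<n\le X$, and put
$$T=\log X,\qquad \Lambda=\log T.$$
For $n$ above a large absolute constant, we make the following definitions.

- $n$ has **type I** if there is a prime $\ell\,\|\,n$ with $T^{200}<\ell\le X^{1/2}T^{-60}$.
- $n$ has **type II** if $n=pm$, where $p>X^{1/2}$, $m$ is $T^{200}$-smooth, and there are primes $q\,\|\,m$ and $\ell\,\|\,m$ with $q\ge\Lambda^{300}$ and $\ell\ge q^4T$.
- $n$ is **regular** if it has type I or type II. No integer has both types.

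Independently of this, call $n$ **sporadic** if it lies below the absolute constant or if one of the following holds:

- (a) $\ell^2\mid n$ for some $\ell>T^{200}$;
- (b) the largest $T^{200}$-smooth divisor of $n$ exceeds $X^{1/4}$;
- (c) $n$ has two distinct prime factors exceeding $X^{1/2}T^{-60}$.

**Lemma 4.** *The reciprocals of the sporadic integers have a finite sum. If $n$ is neither sporadic nor of type I, then $n=pm$, where $p>X^{1/2}$ and $m$ is $T^{200}$-smooth.*

*Proof.* We count sporadic integers in $(X/2,X]$. Case (a) gives $O(XT^{-200})$ integers. With $\sigma=1/(200\Lambda)$, Rankin's trick bounds the number in case (b) by
$$X^{1-\sigma/4}\prod_{\ell\le T^{200}}(1-\ell^{\sigma-1})^{-1}\ll Xe^{-T/(800\Lambda)}\Lambda^{O(1)}.$$
In case (c), both primes lie between $X^{1/2}T^{-60}$ and $X^{1/2}T^{60}$. The primes in this range have mass $O(\Lambda/T)$, so there are $O(X\Lambda^2/T^2)$ such integers. Hence the sporadic integers in $(X/2,X]$ have mass $O(\Lambda^2/T^2)$, which is summable over $X=2^j$.

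Now let $n$ be neither sporadic nor of type I, and let $m\le X^{1/4}$ be its largest $T^{200}$-smooth divisor. Each prime factor of $n/m$ divides $n$ exactly once, and therefore exceeds $X^{1/2}T^{-60}$. There is at most one such prime, and $n/m>X^{3/4}/2>X^{1/2}$. ∎

## 3. Pieces and their subsums

Throughout this section, $\varepsilon\in(0,1/100]$ is fixed and $X$ is a power of 2 that is large in terms of $\varepsilon$. We repeatedly use the fact that a nonzero integer of absolute value at most $X$ has at most $T$ distinct odd prime factors.

### 3.1. Boxes

Let $\mathcal P_y$ be the set of primes in $(y/2,y]$. A *box* at scale $X$ consists of powers of two $y,z$, a number $\kappa$, and sets $U,V$ of one of the following two kinds. In both cases we put $Y=yz$.

**Type I.** Here $\kappa=T^{-3}$, $z=1$, $T^{200}\le y\le X^{1/2}T^{-59}$, and
$$V=\mathcal P_y,\qquad U=\{1,\dots,2X/y\}.$$

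**Type II.** Here $\kappa=\Lambda^{-5}$, $z\ge\Lambda^{300}$, $(z/2)^4T\le y\le2T^{200}$, and
$$V=\{\ell q:\ell\in\mathcal P_y,\ q\in\mathcal P_z\},$$
$$U=\{pm\le4X/Y:\ p>X^{1/2},\ m\text{ is }T^{200}\text{-smooth}\}.$$

By the definitions, every regular $n\in(X/2,X]$ can be written as $n=uv$ with $u\in U$, $v\in V$ and $\gcd(u,v)=1$, for some box of the same type as $n$.

In type I we have $|V|\gg Y/T$. In type II we have
$$|V|\gg\frac{Y}{\Lambda^2},\qquad \frac{X}{YT}\ll|U|\ll\frac{X\Lambda}{YT}.\tag{2}$$
The lower bound for $|U|$ comes from $m=1$. For the upper bound, each $m$ allows $O(X/(YmT))$ primes $p$, and $\sum1/m\ll\Lambda$. Consequently, in both types,
$$|V|\ge2\kappa Y,\qquad \kappa^3|U||V|\ge4XT^{-11},\qquad \kappa^{17}|\mathcal P_y|>T,\qquad \kappa\log Y=o(1).\tag{3}$$

Put
$$H=\kappa^{27}y/z,\qquad E_0=\kappa^{-28}z^2T.$$
Then
$$H>4E_0,\qquad 128\,Y^2E_0\le\kappa^3|U||V|,\qquad TY/H=\kappa E_0.\tag{4}$$
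Indeed, $H/E_0=\kappa^{55}y/(z^3T)$ is at least $T^{34}$ in type I and at least $\Lambda^{25}/16$ in type II. Also, $Y^2E_0$ is at most $XT^{-33}$ in type I and is $T^{O(1)}$ in type II.

### 3.2. Robust graphs

Fix a box. A *graph in the box* is a bipartite graph whose vertex set $W$ lies in the formal disjoint union $U\sqcup V$, subject to two conditions:

- every edge $(u,v)$ has $\gcd(u,v)=1$ and $uv\in(X/2,X]$;
- distinct edges have distinct products.

We identify each edge with its product.

For $S\subseteq U\sqcup V$, put
$$\mu(S)=\frac{|S\cap U|}{|U|}+\frac{|S\cap V|}{|V|}.$$
For a vertex $a$, let $d_S(a)$ be the number of its neighbours in $S$, divided by the size of the class ($U$ or $V$) opposite to $a$. For disjoint sets $S,S'$, let $d(S,S')$ be the number of edges between them, divided by $|U||V|$. Thus
$$d(S,S')=\sum_{a\in S'}\mu(\{a\})\,d_S(a).$$

Call the graph *robust* if $\mu(W)\ge\kappa$ and
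$$d(S,W\setminus S)\ge\kappa\,\mu(S)\,\mu(W\setminus S)\qquad\text{for all }S\subseteq W.\tag{5}$$
A **piece** is the edge set $B$ of a robust graph.

Each vertex has $\mu(\{a\})\le\kappa/2$. Applying (5) to single vertices, and then summing degrees, gives
$$d_W(a)\ge\frac{\kappa^2}2\quad(a\in W),\qquad |B|\ge\frac{\kappa^3}4|U||V|\ge XT^{-11}.\tag{6}$$
In particular there are no isolated vertices, so $Q(B)$ is the least common multiple of the vertices. Since $B\subseteq(X/2,X]$, we also have
$$T^{-11}\le R(B)<1.\tag{7}$$

**Lemma 5.** *After deleting at most $3\kappa|U||V|$ edges, the edge set of any graph in the box is a disjoint union of pieces.*

*Proof.* Start with the whole vertex set as one part. Whenever a part has a cut violating (5), split it and delete the edges across the cut. Each pair of vertices is separated at most once, and $\mu(U\sqcup V)=2$. So at most $2\kappa|U||V|$ edges are deleted.

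Next delete all edges in the final parts $W'$ with $\mu(W')<\kappa$. Such a part has at most $\frac14\mu(W')^2|U||V|$ edges, so this costs at most $\frac12\kappa|U||V|$ edges in total. The remaining parts are robust. ∎

**Lemma 6.** *Suppose a bipartite graph between $U'$ and $V'$ has at least $\delta|U'||V'|$ edges. Then there is $u_0\in U'$ such that at least $\frac12\delta^2|U'|$ vertices $u\in U'$ have at least $\frac12\delta^2|V'|$ common neighbours with $u_0$.*

*Proof.* Let $c(u,u')\in[0,1]$ be the proportion of $V'$ adjacent to both $u$ and $u'$, where $u=u'$ is allowed. By Cauchy–Schwarz, the mean of $c$ is at least $\delta^2$. Choose $u_0$ so that $c(u_0,\cdot)$ has mean at least $\delta^2$. Values below $\delta^2/2$ contribute at most half of $\delta^2$ to this mean. ∎

### 3.3. Separating residues at one vertex

**Lemma 7.** *Let $a\in U\sqcup V$, and let $t$ be an integer with $a\nmid t$. Let $\Gamma$ be a subset of the opposite class, of relative size at least $\kappa^8$, whose elements are coprime to $a$. Then*
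$$\sum_{\substack{b\in\Gamma\\ \|t\bar b/a\|\ge1/Y}}\Big\|\frac{t\bar b}a\Big\|^2\ge H.$$

*Proof.* **Case 1: $a\in V$, type I.** Put $\eta=\kappa^9\ge1/Y$. Since $a$ is prime, the condition $\|t\bar b/a\|<\eta$ confines $b$ to at most $2\eta a$ residue classes modulo $a$. Since $U$ is an interval with $|U|\ge a$, these classes contain at most $4\eta|U|\le|\Gamma|/2$ elements of $U$. So the sum is at least $\kappa^{26}|U|/2\ge H$.

**Case 2: $a\in V$, type II.** Every $b\in\Gamma$ has $\|t\bar b/a\|\ge1/a\ge1/Y$. So the sum is at least $\kappa^8|U|/Y^2\ge X^{1/2}\ge H$.

In the remaining cases $a=u\in U$. Suppose that $\eta\le1/4$, $v\in\Gamma$ and $\|t\bar v/u\|<\eta$. Multiplying the least absolute residue of $t\bar v$ modulo $u$ by $v$ gives an integer $j_v$ with
$$j_v\equiv t\pmod u,\qquad v\mid j_v,\qquad 0<|j_v|<\eta uv\le X.\tag{8}$$

**Case 3: $a=u\in U$, type I.** Take $\eta=\kappa^9\ge1/Y$. By (8), there are at most $2\eta y+1\le3\eta y$ possible values of $j_v$. Each is divisible by at most $T$ primes $v$. So at most $3\eta yT$ elements of $\Gamma$ have $\|t\bar v/u\|<\eta$. This is at most $|\Gamma|/2$, since $|\Gamma|\gg\kappa^8y/T$ and $\kappa=T^{-3}$. The sum is therefore at least $\kappa^{26}|V|/2\ge H$.

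**Case 4: $a=u\in U$, type II.** Take $\eta=1/(4z)\ge1/Y$. Suppose that at least half of the elements $v=\ell q$ of $\Gamma$ have $\|t\bar v/u\|<\eta$. These elements form a bipartite graph between $\mathcal P_y$ and $\mathcal P_z$ of density at least $\kappa^8/2$.

By (8), $|j_{\ell q}|<u\ell/4$, and the residue of $j_{\ell q}$ modulo $u\ell$ does not depend on $q$. Hence $j_{\ell q}$ depends only on $\ell$. Call it $j(\ell)$.

By Lemma 6, there is $\ell_0$ such that at least $\kappa^{17}|\mathcal P_y|>T$ primes $\ell$ have at least $\kappa^{17}|\mathcal P_z|$ common neighbours with $\ell_0$. Note that $\kappa^{17}|\mathcal P_z|\gg\Lambda^{214}$, which exceeds $\log y$ by an unbounded factor.

For each such $\ell$, the integer $(j(\ell)-j(\ell_0))/u$ has absolute value at most $y/2$. It is divisible by every common neighbour $q$, because $q\nmid u$. So it is zero. Thus $j(\ell_0)$ is divisible by more than $T$ primes $\ell$, contradicting (8).

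Hence at least half of $\Gamma$ has $\|t\bar v/u\|\ge\eta$, and the sum is at least $\kappa^8|V|/(32z^2)\ge H$. ∎

### 3.4. The energy of a frequency

Fix a piece $B$ with vertex set $W$, and put $Q=Q(B)$. For $h\in\mathbb Z$, define the *energy*
$$E(h)=\sum_{n\in B}\|h/n\|^2.$$
For coprime $u,v$ we have
$$\frac h{uv}\equiv\frac{h\bar v}u+\frac{h\bar u}v\pmod1.\tag{9}$$

We first show that only small integers have low energy.

**Lemma 8.** *If $E(h)\le E_0$, then $h\equiv x\pmod Q$ for some integer $x$ with $|x|\le X/(4Y)$.*

*Proof.* Call an edge $n$ *quiet* if $\|h/n\|\le1/(4Y)$. At most $16Y^2E_0$ edges are not quiet. By (4) and (6), at least $\kappa^3|U||V|/8$ edges are quiet.

For a quiet edge $n=uv$, the least absolute residue of $h$ modulo $n$ has absolute value at most $n/(4Y)\le u/4$. These residues, for the quiet edges at a given $u$, are congruent modulo $u$ and hence equal. Call their common value $x_u$. Then $|x_u|\le X/(4Y)$, and $x_u\equiv h\pmod{uv}$ for every quiet edge $uv$.

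Apply Lemma 6 to the quiet edges. We obtain $u_0$ such that at least $\kappa^7|U|$ vertices $u$ share at least $\kappa^7|V|$ quiet neighbours with $u_0$. For each such $u$, every shared neighbour divides $x_u-x_{u_0}$. These neighbours involve at least $\kappa^7|\mathcal P_y|>T$ distinct primes of $\mathcal P_y$. Hence $x_u=x_{u_0}$.

Put $x=x_{u_0}$, $t=h-x$ and $S=\{a\in W:a\mid t\}$. We have shown that $\mu(S)\ge\kappa^7$.

Suppose that $S\ne W$. By (5), some $a\in W\setminus S$ has $d_S(a)\ge\kappa\mu(S)\ge\kappa^8$. For each neighbour $b\in S$ of $a$, formula (9) gives
$$\frac h{ab}\equiv\frac{t\bar b}a+\frac x{ab}\pmod1,\qquad \Big|\frac x{ab}\Big|\le\frac1{2Y}.$$
So $\|h/(ab)\|\ge\frac12\|t\bar b/a\|$ whenever $\|t\bar b/a\|\ge1/Y$. Lemma 7 now gives $E(h)\ge H/4>E_0$, a contradiction. Therefore $S=W$, which means that $Q\mid h-x$. ∎

The number $Q$ of frequencies may be far larger than $e^{E_0}$. The next lemma shows that their total weight is nevertheless small.

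**Lemma 9.** *We have $\displaystyle\sum_{h\bmod Q}e^{-\varepsilon E(h)}\le e^{\varepsilon E_0/2}$.*

*Proof.* Say that a set $\Gamma$ of neighbours of a vertex $a$ *controls* $a$ if
$$\sum_{b\in\Gamma}\|t\bar b/a\|^2\ge50T/\varepsilon\qquad\text{whenever }a\nmid t.$$
Suppose this holds. Let $\xi_b$ be arbitrary real numbers, and put $g(s)=\sum_{b\in\Gamma}\|s\bar b/a+\xi_b\|^2$. For $s\not\equiv s'\pmod a$, the triangle inequality gives $2g(s)+2g(s')\ge50T/\varepsilon$. So at most one residue $s$ has $g(s)<12T/\varepsilon$. Since $a\le X$, it follows that
$$\sum_{s\bmod a}e^{-\varepsilon g(s)}\le1+X^{-11}.\tag{10}$$

By (4), $H\ge100T/\varepsilon$. So by (6) and Lemma 7, every vertex is controlled by its full neighbourhood.

Form $V_0\subseteq W\cap V$ by keeping each vertex independently with probability $\rho=100T/(\varepsilon H)\le1$. Fix $u\in W\cap U$ and $t\not\equiv0\pmod u$. The sum of $\|t\bar v/u\|^2$ over the neighbours $v\in V_0$ of $u$ is a sum of independent variables in $[0,1]$. Its mean $M$ is at least $\rho H=100T/\varepsilon$. By Chernoff's inequality, it is less than $M/2$ with probability at most $e^{-M/8}\le X^{-12}$.

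There are at most $X^2$ pairs $(u,t\bmod u)$. By Markov's inequality, $|V_0|\le2\rho Y$ with probability at least $1/2$. We may therefore fix $V_0$ with $|V_0|\le2\rho Y$ such that every $u\in W\cap U$ is controlled by its neighbours in $V_0$.

The map $h\bmod Q\mapsto(h\bmod a)_{a\in W}$ is injective. By (9), the sum in the lemma is at most
$$\sum_{(h_a)}\ \prod_{uv\in B}\exp\Big(-\varepsilon\Big\|\frac{h_u\bar v}u+\frac{h_v\bar u}v\Big\|^2\Big),$$
where the $h_a\in\mathbb Z/a\mathbb Z$ now vary independently.

First sum over each $h_v$ with $v\in(W\cap V)\setminus V_0$, applying (10) to all the edges at $v$. Only the edges meeting $V_0$ remain. Next sum over each $h_u$, applying (10) to the remaining edges at $u$. Finally sum trivially over the $h_v$ with $v\in V_0$. The result is at most
$$(1+X^{-11})^{2X}\,Y^{2\rho Y}\le2\exp\big(200\varepsilon^{-1}\kappa E_0\log Y\big),$$
by (4). Since $\kappa\log Y=o(1)$ and $E_0\to\infty$, the lemma follows. ∎

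### 3.5. The subsums of a piece

**Proposition 10.** *Let $B$ be a piece at a scale $X$ that is large in terms of $\varepsilon$. Then every*
$$\xi\in Q(B)^{-1}\mathbb Z\cap\big[\varepsilon R(B),(1-\varepsilon)R(B)\big]$$
*is the mass of a subset of $B$.*

*Proof.* Put $\vartheta=\xi/R(B)$, and form $S\subseteq B$ by keeping each element independently with probability $\vartheta$. Both $R(S)$ and $\xi$ lie in $[0,1)$, so they are equal if they are congruent modulo 1. By orthogonality,
$$Q\cdot\mathbb P\big(R(S)=\xi\big)=\sum_{-Q/2<h\le Q/2}\Phi(h),$$
where
$$\Phi(h)=\prod_{n\in B}\mathrm e(-\vartheta h/n)\big(1-\vartheta+\vartheta\,\mathrm e(h/n)\big).$$
The identity $|1-\vartheta+\vartheta\,\mathrm e(x)|^2=1-4\vartheta(1-\vartheta)\sin^2\pi x$ gives $|\Phi(h)|\le e^{-2\varepsilon E(h)}$. We split the sum into three ranges.

*The range $|h|\le X^{3/5}$.* The factor belonging to $n$ equals
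$$\exp\big(-2\pi^2\vartheta(1-\vartheta)h^2/n^2+O(|h|^3/X^3)\big).$$
Hence $\arg\Phi(h)=O(X^{-1/5})$, and so $\operatorname{Re}\Phi(h)\ge0$. Since $\Phi(0)=1$, this range contributes at least 1 to the real part.

*The range $X^{3/5}<|h|\le X/4$.* Here $\|h/n\|=|h|/n$. By (6), $E(h)\ge|B|X^{-4/5}\ge X^{1/6}$. This range contributes $o(1)$.

*The range $X/4<|h|\le Q/2$.* Lemma 8 gives $E(h)>E_0$. By Lemma 9, the contribution has absolute value at most
$$e^{-\varepsilon E_0}\sum_{h\bmod Q}e^{-\varepsilon E(h)}\le e^{-\varepsilon E_0/2}=o(1).$$

The probability is therefore positive. ∎

## 4. The structure of unit-free sets

**Proposition 11.** *For each $\varepsilon\in(0,1/100]$ there is $n_0$ with the following property. Every finite unit-free set $A$ of regular integers exceeding $n_0$ has a partition $A=A_0\sqcup C_1\sqcup\dots\sqcup C_k$ such that, with $r_i=R(C_i)$ and $Q_i=Q(C_i)$:*

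1. *$R(A_0)\le\varepsilon$.*
2. *Each $C_i$ is a nonempty union of pieces, and the elements of each piece have the same type as its box.*
3. *$r_i\le1+12\varepsilon$ for every $i$.*
4. *$\gcd(Q_i,Q_j)<1/(\varepsilon r_ir_j)$ whenever $i\ne j$.*

*Proof.* Assign to each $n\in A$ one box of its own type and one factorization $n=uv$ in that box. This defines a graph in each box. Apply Lemma 5 to each graph, and let $A_0$ be the set of deleted edges.

At scale $X$ there are $O(T)$ boxes of type I, each losing mass $O(T^{-3})$. There are $O(\Lambda^2)$ boxes of type II, each losing mass $O(\Lambda^{-4}/T)$ by (2). The total loss at scale $X$ is thus $O(1/(T\Lambda^2))$, which is summable over $X=2^j$. So property 1 holds if $n_0$ is large.

Put $f(r)=\varepsilon(r+r^2)$ and $I(r)=[f(r),\,r-f(r)]$. Call a nonempty union $C$ of our pieces a *cluster* if every element of $Q(C)^{-1}\mathbb Z\cap I(R(C))$ is the mass of a subset of $C$. By Proposition 10, each piece is a cluster.

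If a cluster has mass $r\le3$, then $f(r)\le12\varepsilon<1$. Since $A$ is unit-free, $1\notin I(r)$, and therefore
$$r<1+12\varepsilon<3/2.\tag{11}$$

*Claim.* Let $C_1,C_2$ be disjoint clusters of masses $r_1,r_2\le3/2$. If $g=\gcd(Q_1,Q_2)\ge1/(\varepsilon r_1r_2)$, then $C_1\cup C_2$ is a cluster.

To prove this, take $\xi\in Q(C_1\cup C_2)^{-1}\mathbb Z\cap I(r_1+r_2)$. We have
$$Q_1^{-1}\mathbb Z+Q_2^{-1}\mathbb Z=Q(C_1\cup C_2)^{-1}\mathbb Z,\qquad Q_1^{-1}\mathbb Z\cap Q_2^{-1}\mathbb Z=g^{-1}\mathbb Z.$$
So the numbers $\xi_1\in Q_1^{-1}\mathbb Z$ with $\xi-\xi_1\in Q_2^{-1}\mathbb Z$ form a coset of $g^{-1}\mathbb Z$.

Write $I(r_i)=[a_i,b_i]$. The conditions $\xi_1\in I(r_1)$ and $\xi-\xi_1\in I(r_2)$ define a closed interval of length
$$\min\{b_1-a_1,\ \ b_2-a_2,\ \ \xi-a_1-a_2,\ \ b_1+b_2-\xi\}.$$
Here $b_i-a_i\ge r_i/2\ge\varepsilon r_1r_2$. The last two terms are at least
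$$f(r_1+r_2)-f(r_1)-f(r_2)=2\varepsilon r_1r_2.$$
The interval thus has length at least $1/g$, so it contains a point $\xi_1$ of the coset. Representing $\xi_1$ in $C_1$ and $\xi-\xi_1$ in $C_2$ proves the claim.

Start with the pieces, and merge two clusters whenever they violate property 4. Each merge produces a cluster of mass at most 3, so (11) holds throughout. The process terminates in the required partition. ∎

## 5. The upper bound in Theorem 1

Let $A\subseteq[1,N]$ be unit-free, with $\omega(n)\ge\alpha L$ for all $n\in A$. Put $K=\lfloor e/\alpha\rfloor$. We show that $R(A)\le K+o(1)$.

Every element of $A$ is at least $2^{\alpha L}$. By Lemma 4, the sporadic elements therefore have mass $o(1)$. Any other element that is not of type I has the form $pm$, where $m$ is $(\log2N)^{200}$-smooth. These elements have mass at most
$$2^{-\alpha L}\sum_{p\le N}\frac2p\prod_{q\le(\log2N)^{200}}\Big(1+\frac2{q-1}\Big)\ll2^{-\alpha L}L^3=o(1).$$

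Fix $\varepsilon\in(0,1/100]$, and apply Proposition 11 to the type I elements of $A$. By (7), $r_i\ge(\log2N)^{-11}$. By property 4, each prime exceeding $w=(\log N)^{23}$ divides at most one $Q_i$. Hence the numbers
$$\sigma_i=\sum_{p\mid Q_i,\ p>w}\frac1{p-1}$$
satisfy $\sum_i\sigma_i\le L$ for large $N$. For any fixed $s\ge1$,
$$r_i\le s^{-\alpha L}\prod_{p\mid Q_i}\Big(1+\frac s{p-1}\Big)\le\exp\big(-\alpha L\log s+s\sigma_i+O_s(\log L)\big).\tag{12}$$

First take $s=e^{13/\alpha}$. Comparing (12) with the lower bound for $r_i$ gives $\sigma_i\ge L/s$. So there are at most $e^{13/\alpha}$ clusters.

At most $K$ clusters have $\sigma_i>L/(K+1)$. For each of the others, take $s=\alpha(K+1)>e$ in (12). This gives
$$r_i\le\exp\big(-\alpha L(\log s-1)+O_\alpha(\log L)\big)=o(1).$$
Hence $R(A)\le\varepsilon+K(1+12\varepsilon)+o(1)$. Since $\varepsilon$ is arbitrary, the upper bound follows. ∎

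## 6. Sharpness in Theorem 1, and the proof of Theorem 2

Suppose $S_1$ and $S_2$ each have mass less than 1, and $\gcd(Q(S_1),Q(S_2))=1$. Then $S_1\cup S_2$ is unit-free. Indeed, if two fractions with coprime denominators sum to 1, then both are integers, and the only integer subsum of $S_i$ is 0. The next lemma supplies many such pairs.

**Lemma 12.** *Fix $c\in(0,1)$. Put $w=\lceil40/c^2\rceil$ and $P=\prod_{p\le w}p$, and let $N$ be large in terms of $c$. Let $\gcd(a_1,a_2,P)=1$. For $i=1,2$, let $D_i\subseteq[1,N]$ be a set of typical integers congruent to $a_i$ modulo $P$, with $R(D_i)\ge c(\log N)/P$. Then there are $S_i\subseteq D_i$ with*
$$1-(\log N)^{-1/2}\le R(S_i)<1,\qquad \gcd(Q(S_1),Q(S_2))=1.$$

*Proof.* Assign each prime in $(w,N]$ independently and uniformly to side 1 or side 2. Let $\omega'(n)$ count the distinct prime factors of $n$ that exceed $w$. Let $D_i'$ be the set of $n\in D_i$ for which all these primes lie on side $i$. Put
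$$Z_i=\sum_{n\in D_i'}\frac{2^{\omega'(n)}}n.$$
Then $\mathbb EZ_i=R(D_i)$, and
$$\operatorname{Var}Z_i=\sum_{n,n'\in D_i}\frac{2^{\omega'(\gcd(n,n'))}-1}{nn'}=\sum_g\Big(\sum_{n\in D_i,\ g\mid n}\frac1n\Big)^2,$$
where $g>1$ runs over the squarefree integers coprime to $P$.

In the inner sum, $n/g$ lies in a single class modulo $P$, so the inner sum is at most $2(\log N)/(gP)$. Since $g>w$, the variance is at most $4(\log N)^2/(wP^2)$. By Chebyshev's inequality,
$$\mathbb P\big(Z_i<R(D_i)/2\big)\le\frac{16}{wc^2}<\frac12.$$
So some assignment has $Z_i\ge R(D_i)/2$ for both $i$. For this assignment,
$$R(D_i')\ge2^{-1.05L}\,\frac{c\log N}{2P}>1,$$
because $1.05\log2<1$.

Every typical integer is at least $2^{0.95L}\ge(\log N)^{1/2}$. We can therefore choose $S_i\subseteq D_i'$ of the required mass greedily. No prime above $w$ divides both $Q(S_1)$ and $Q(S_2)$, by construction. No prime up to $w$ does either, since $\gcd(a_1,a_2,P)=1$. ∎

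**Sharpness in Theorem 1.** Put $N'=N^{1+\delta}$. By Dickman's theorem (see [3, Section 2]), there is $c=c(\delta,\theta)\in(0,1)$ such that the integers in $[N^{1+\delta/2},N']$ with all prime power divisors at most $N^\theta$ have mass at least $4c\log N'$.

Take $w$ and $P$ as in Lemma 12. Write each of these integers as $dn$, where $d$ is $w$-smooth and $\gcd(n,P)=1$. The sum of $1/d$ over all $w$-smooth $d$ converges to $P/\varphi(P)$. So the integers with $d>N^{\delta/2}$ have mass $o(\log N)$.

It follows that the integers $n\in[N,N']$ that are coprime to $P$ and have all prime power divisors at most $N^\theta$ have mass at least $3c(\varphi(P)/P)\log N'$. Requiring them also to be typical for $N'$ and to lie in $\mathcal C'(N,N';\theta)$ loses mass $o(\log N)$. So some reduced class modulo $P$ contains a set $D$ of them with $R(D)\ge c(\log N')/P$.

Apply Lemma 12 with $N'$ in place of $N$ and $D_1=D_2=D$. The resulting sets $S_1,S_2$ are disjoint, and their union is unit-free with mass $2-o(1)$. This completes the proof of Theorem 1. ∎

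**Proof of Theorem 2.** Let $\chi(N)$ be the least number of unit-free sets that partition $\{2,\dots,N\}$. Since $F(r)=\min\{N:\chi(N)>r\}$, it suffices to show that
$$\chi(N)=\big(\tfrac12+o(1)\big)\log N.$$

The typical integers have mass $(1-o(1))\log N$. By Theorem 1 with $\alpha=0.95$, a unit-free set of typical integers has mass at most $2+o(1)$. This gives the lower bound for $\chi(N)$.

For the upper bound, fix $c\in(0,1)$ and take $P$ as in Lemma 12. Group the residues modulo $P$ into the $P/2$ pairs $(a,a+1)$ with $a$ even. The typical integers in each residue class have mass $(1+o(1))(\log N)/P$.

For each pair of classes, apply Lemma 12 repeatedly to the uncoloured typical integers, giving $S_1\cup S_2$ a new colour each time. Stop when the uncoloured typical integers in one of the two classes have mass less than $c(\log N)/P$. Each step removes mass $1-o(1)$ from each class. So there are at most $(1+o(1))(\log N)/P$ steps, and both classes end with uncoloured mass at most $(c+o(1))(\log N)/P$.

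In total we have used at most $(\frac12+o(1))\log N$ colours. The uncoloured integers in $\{2,\dots,N\}$ have mass $M\le(c+o(1))\log N$. Split them into singletons, and merge two parts whenever their total mass is less than 1. At the end, at most one part has mass below $1/2$. So there are at most $2M+1$ parts, and all are unit-free. Thus $\chi(N)\le(\frac12+2c+o(1))\log N$, and $c$ is arbitrary. ∎

## 7. Proof of Theorem 3

### 7.1. The lower bound

Let $p_0$ be a large constant. For $p_0<p\le\sqrt N$, let $M_p$ be the least common multiple of the integers up to $x=\frac14\log p$. By the prime number theorem, $M_p\le p^{1/3}$. Put
$$A=\{pm:\ p_0<p\le\sqrt N,\ m\mid M_p\}\subseteq[1,N].$$
In each element $pm$, the prime $p$ is the largest prime factor.

Let $S\subseteq A$ be nonempty, and let $p$ be the largest prime dividing an element of $S$. The multiples of $p$ in $S$ have mass $a/(pM_p)$, where $a$ is an integer with $0<a\le M_p^2<p$. So $p$ divides the reduced denominator of $R(S)$. Hence $A$ is unit-free.

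Write $M_p=\prod_{q\le x}q^{k_q}$. Then $q^{k_q+1}\ge\max(x,q^2)$, so $\sum_{q\le x}q^{-k_q-1}\ll x^{-1/2}$. By (1),
$$\sum_{m\mid M_p}\frac1m=\prod_{q\le x}\frac{1-q^{-k_q-1}}{1-q^{-1}}=e^\gamma\log\log p+O(1).$$
Dividing by $p$ and summing gives $\lambda(N)\ge R(A)=\frac12e^\gamma L^2+O(L)$.

The upper bound in Theorem 3 follows by adding the bounds in the next two lemmas.

### 7.2. The integers that are not regular

**Lemma 13.** *The integers up to $N$ that are not regular have mass at most $\frac12e^\gamma L^2+O(L(\log L)^2)$.*

*Proof.* By Lemma 4, apart from a set of mass $O(1)$, these integers have the form $n=pm$, where $p>X^{1/2}$ is large and $m$ is $T^{200}$-smooth.

Fix $p$. Put $\tau=\log p$ and $D=(2\log\tau)^{300}$. Then $T\le2\tau$ and $\Lambda^{300}\le D$. So $m$ is $(2\tau)^{200}$-smooth. Since $n$ is not of type II,
$$\text{if }\ell\,\|\,m,\text{ then no prime }q\,\|\,m\text{ lies in }\big[D,(\ell/2\tau)^{1/4}\big].\tag{13}$$

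Put $y_1=2\tau D^4$. The integers $m$ with no prime $\ell\,\|\,m$ above $y_1$ have mass at most
$$\prod_{q\le y_1}\Big(1-\frac1q\Big)^{-1}\prod_{q>y_1}\Big(1+\frac1{q(q-1)}\Big)=e^\gamma\log y_1+O(1)=e^\gamma\log\tau+O(\log L).$$

For any other $m$, let $\ell>y_1$ be the largest prime with $\ell\,\|\,m$. The integer $m$ is a squarefull number times the product of the primes that divide it exactly once. The squarefull numbers have a finite reciprocal sum. So by (13), the integers $m$ with a given $\ell$ have mass
$$\ll\frac1\ell\prod_{q<D}\Big(1+\frac1q\Big)\prod_{(\ell/2\tau)^{1/4}<q<\ell}\Big(1+\frac1q\Big)\ll\frac{\log\ell}{\ell}\cdot\frac{\log D}{\log(\ell/2\tau)}.$$
The primes $\ell\in(2\tau e^j,2\tau e^{j+1}]$ therefore contribute $O((\log D)/j)$. Only $1\le j\ll L$ occur, so the total is $O((\log L)^2)$.

Thus, for each $p$, the possible $m$ have mass at most $e^\gamma\log\log p+O((\log L)^2)$. Divide by $p$, sum over $p\le N$, and use (1). ∎

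### 7.3. The regular integers

**Lemma 14.** *A unit-free set of regular integers up to $N$ has mass $O(L)$.*

*Proof.* Take $\varepsilon=1/100$, and let $n_0$ be a sufficiently large constant. Discard the sporadic elements and the elements up to $n_0$, at a cost of $O(1)$. Apply Proposition 11 to the rest. Let $C_i^*$ be the set of $n\in C_i$ that have at least two distinct prime factors exceeding $400/r_i^2$.

**Step 1: $\sum_iR(C_i^*)\ll L$.** Fix $\rho\in\{2,1,\frac12,\frac14,\dots\}$, and consider the clusters with $\rho/2<r_i\le\rho$. Put $w=400/\rho^2$. By property 4, each prime above $w$ divides $Q_i$ for at most one of these clusters. Hence the numbers
$$\sigma_i=\sum_{p\mid Q_i,\ p>w}\frac1{p-1}$$
have sum $O(L)$ over these clusters.

Every element of $C_i^*$ has two distinct prime factors above $w$. So if $\sigma_i\le1$, then
$$R(C_i^*)\le\prod_{p\le w}\Big(1-\frac1p\Big)^{-1}\sum_{j\ge2}\frac{\sigma_i^j}{j!}\ll\sigma_i^2\log w.$$
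Also $R(C_i^*)\le\rho$. Taking the geometric mean of these two bounds gives
$$R(C_i^*)\ll\sigma_i\sqrt{\rho\log w}.$$
This also holds when $\sigma_i>1$, because $\rho\le\log w$. These clusters therefore contribute $O\big(L\sqrt{\rho\log(400/\rho^2)}\big)$. Summing over $\rho$ gives $O(L)$.

**Step 2: every type I element of $C_i$ lies in $C_i^*$.** Let $n\in C_i$ have type I and scale $X$. By (7), $400/r_i^2\le400T^{22}<T^{200}$. There is a prime $\ell\,\|\,n$ with $T^{200}<\ell\le X^{1/2}$. Since $n/\ell>X^{1/4}$ and $n$ is not sporadic, $n/\ell$ also has a prime factor above $T^{200}$. So $n\in C_i^*$.

**Step 3: only $O(L^{12})$ clusters contain a type II piece.** Fix $y$, and consider the clusters that contain a type II piece with this parameter, at any scale. Such a piece has $T\le y$, so its cluster has $r_i\ge y^{-11}$. By the degree bound in (6), $Q_i$ is divisible by at least
$$\tfrac12\Lambda^{-10}|\mathcal P_y|\ge(\log y)^{-11}|\mathcal P_y|$$
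primes of $\mathcal P_y$.

For two such clusters, $\gcd(Q_i,Q_j)<100y^{22}$. Since $y\ge\log n_0$ is large, they share at most 22 primes of $\mathcal P_y$. If there were $J=\lceil2(\log y)^{11}\rceil$ such clusters, they would together use at least
$$2|\mathcal P_y|-22J^2>|\mathcal P_y|$$
primes of $\mathcal P_y$, which is impossible. So there are $O((\log y)^{11})$ such clusters. Summing over the powers of two $y\le2(\log2N)^{200}$ proves the claim.

**Step 4: the remaining type II elements.** By Step 3, the clusters that contain a type II piece and have $r_i<L^{-12}$ have total mass $O(1)$.

Now suppose that $r_i\ge L^{-12}$ and that $n\in C_i\setminus C_i^*$ has type II. By definition, $n$ has two distinct prime factors exceeding $T$. Hence $T\le400/r_i^2\le400L^{24}$. So $n=pm$, where $\log p\le400L^{24}$ and $m$ is $(400L^{24})^{200}$-smooth. By Mertens' estimates, all such integers together have mass $O((\log L)^2)$.

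Adding these contributions proves the lemma, and completes the proof of Theorem 3. ∎
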